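\documentclass[a4paper,11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\eps}{\epsilon}
\newcommand{\hS}{\widehat{\Sigma}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\divg}{div}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}

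\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{outline}{Outline of the paper}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{rem*}{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[Area, curvature and index of minimal hypersurfaces]
{Area, curvature and index of\\ embedded minimal hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Min-max methods, including those based on the Allen--Cahn equation, produce
minimal hypersurfaces with an upper bound on their Morse index. We show that the
index controls the geometry at rates comparable to those of Weyl's law. In a
closed manifold of dimension $n+1\geq4$ with positive Ricci curvature, the index
of an embedded minimal hypersurface grows at least like the power $n-1$ of its
area if $n+1\leq7$. In all higher dimensions, where a singular set of codimension
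seven is allowed, it grows at least like the power $3(n+1)/5$. For an arbitrary
metric we bound $\int\abs{A}^2$ by the area and the power $3/(n+1)$ of the index,
and this exponent is optimal. The proofs rest on a divergence identity for the
inscribed radius.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed Riemannian manifold of dimension $n+1$. For every
$k\geq1$, min-max theory provides a minimal hypersurface $\Sigma_k\subset M$ of
area at most $Ck^{1/(n+1)}$, smooth outside a set of dimension at most $n-7$. In
the Allen--Cahn approach this is due to Guaraco~\cite{Gua18} and
Gaspar--Guaraco~\cite{GG18}. The index of $\Sigma_k$ is at most $k$, by the work
of Hiesmayr~\cite{Hie18} and Gaspar~\cite{Gas20}, and of
Marques--Neves~\cite{MN16} in the Almgren--Pitts setting. Such bounds are useful
to the extent that the index controls the geometry of a minimal hypersurface.
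The general results in this direction, such as Sharp's compactness
theorem~\cite{Sha17} and the estimates of Chodosh--Ketover--Maximo~\cite{CKM17}
and Song~\cite{Son23} for the topology, assume a bound on the area. For an
arbitrary metric the area is indeed not bounded in terms of the
index~\cite{CM99}.

Under a positive curvature assumption one expects more, and for $n=2$ more is
known. If the Ricci curvature is positive, the area of an embedded minimal
surface is at most linear in its genus, by Choi--Wang~\cite{CW83}. The genus of
an orientable two-sided minimal surface is in turn at most linear in its index.
This was proved for special metrics in~\cite{ACS18} and the work cited there,
and recently in general by Caniato~\cite{Can26}; see also the earlier
qualitative bounds of~\cite{CKM17}. These arguments are two-dimensional, and we
know of no published quantitative bound for the area in terms of the index when
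$n\geq3$. A linear bound would moreover be far from the behaviour of the min-max
hypersurfaces. For generic metrics and $n\leq6$ their index is comparable to the
power $n+1$ of their area~\cite{Zho20,MN21}.

We prove that in positive Ricci curvature growth of nearly this order is forced
on \emph{every} embedded minimal hypersurface. Write $\abs{\Sigma}$ for the area
of $\Sigma$, and set
\begin{equation}\label{eq:gamma}
\gamma_n=\frac1{n-1}\quad\text{if }3\leq n\leq6,\qquad
\gamma_n=\frac5{3(n+1)}\quad\text{if }n\geq7.
\end{equation}

\begin{cor*}
Let $M$ be a closed Riemannian manifold of dimension $n+1\geq4$ with positive
Ricci curvature. There is $C=C(M)$ such that every closed embedded minimal
hypersurface $\Sigma\subset M$ with $\dim_\calH\sing\Sigma\leq n-7$ satisfies
\[
\abs{\Sigma}\leq C(1+\ind\Sigma)^{\gamma_n}.
\]
\end{cor*}

This follows from our main result, which holds for every metric.

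\begin{thm*}
Let $M$ be a closed Riemannian manifold of dimension $n+1\geq4$, and let
$\eps>0$. Every closed embedded minimal hypersurface $\Sigma\subset M$ with
$\dim_\calH\sing\Sigma\leq n-7$ satisfies
\begin{enumerate}[font=\upshape,label=(\roman*)]
\item $\int_\Sigma\abs{A}^2\leq C(M)\big(\abs{\Sigma}+(1+\ind\Sigma)^{3/(n+1)}\big)$,
\item $\int_\Sigma\Ric(\nu,\nu)\leq\eps\abs{\Sigma}+C(M,\eps)(1+\ind\Sigma)^{\gamma_n}$.
\end{enumerate}
\end{thm*}

For the min-max hypersurfaces, (i) gives
$\int_{\Sigma_k}\abs{A}^2\leq Ck^{3/(n+1)}$ in every closed manifold of
dimension at least four. This is the order of magnitude for a hypersurface of
area $k^{1/(n+1)}$ that bends on the wavelength $k^{-1/(n+1)}$ of the $k$-th
Laplace eigenfunction.

\begin{rem*}
The exponent in (i) is optimal (Remark~\ref{rem:sharp}). We do not determine the
optimal exponent in the corollary. For $n\leq6$ it is at least $1/(n+1)$, because
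in positive Ricci curvature there are embedded minimal hypersurfaces of index at
most $k$ and area comparable to $k^{1/(n+1)}$~\cite{Zho20}. Lawson's surfaces
$\xi_{k,k}\subset S^3$~\cite{Law70}, which have genus $k^2$ and area comparable
to $k$, suggest that the optimal value is $1/n$. We do not prove this.
\end{rem*}

\begin{rem*}
For $n=6$ we use the stable Bernstein theorem in $\RR^7$, from the recent
preprint of Hong--Li--Wang~\cite{HLW26}. Without it our proof gives the exponent
$5/21$ in place of $\gamma_6=1/5$. No Bernstein theorem is used in any other
dimension.
\end{rem*}

The proof plays two length scales against each other. The first is the scale
$\sigma$ on which $\Sigma$ is stable. It is small only near a set of at most
$\ind\Sigma$ points. The second is the inscribed radius $\delta$, which is small
on most of $\Sigma$ when the area is large, because the volume of $M$ is finite.
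Where $\delta$ is small compared to the radius of curvature, we show that it is a
supersolution of an equation of Jacobi type. We test this inequality with
negative powers of $\delta$. The resulting errors involve only the sheets with
$\delta\gtrsim\sigma$, and the points where the curvature is much larger than
$1/\sigma$. The former have controlled area, and the latter are absorbed by the
Schoen--Simon--Yau estimate~\cite{SSY75}. The number of sheets never enters.

Several of these ideas have a history. Covering arguments with a stability
radius were developed by Song~\cite{Son23}, who also separates the sheeted and
non-sheeted parts of a surface. The distance between nearby sheets serves as a
positive Jacobi field in \cite{Sha17,CM20} among many other places, and its
tension with positive Ricci curvature goes back to Frankel~\cite{Fra66}.
Differential inequalities for the inscribed radius are due to
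Andrews~\cite{And12} and Brendle~\cite{Bre13,Bre15}, and a penalised reach is
combined with stability for Allen--Cahn solutions in~\cite{OAI26}. In the
inequalities of Andrews and Brendle, $\abs{A}^2$ appears with the sign opposite
to the one we need. We obtain the favourable sign by computing in the metric of
the parallel hypersurface through the centre of the inscribed ball.

\begin{outline}
Section~\ref{sec:statement} fixes the setting and states the results, including
higher $L^q$--bounds for the curvature. Section~\ref{sec:prelim} introduces the
two scales and proves the differential inequality for the inscribed radius. In
Section~\ref{sec:proof} we combine these into a weighted estimate, from which all
our results follow. Appendix~\ref{app:ssy} derives the form of the
Schoen--Simon--Yau estimate that we use, and Appendix~\ref{app:cut} establishes
the regularity of the inscribed radius.
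\end{outline}

\section{Minimal hypersurfaces, stability and statement of main results}
\label{sec:statement}

Throughout, $(M^{n+1},g)$ is a closed smooth Riemannian manifold and $n\geq3$. We
fix $r_0\in(0,1)$ with $10r_0<\inj M$, so small that
$\Hess\dist(o,\cdot)\leq2g/\dist(o,\cdot)$ on $B(o,2r_0)\setminus\{o\}$ for all
$o\in M$. Constants $C$ depend on $(M,g)$ and on the exponents in use. They never
depend on $\Sigma$, and any further dependence is indicated.

\subsection{Minimal hypersurfaces: basic definitions}
For a closed set $\Sigma\subset M$, let $\reg\Sigma$ be the set of points near
which $\Sigma$ is a smoothly embedded hypersurface, and let
$\sing\Sigma=\Sigma\setminus\reg\Sigma$.

\begin{defn}
A \emph{minimal hypersurface} is a non-empty closed set $\Sigma\subset M$ such
that $\reg\Sigma$ is dense in $\Sigma$, $\dim_\calH\sing\Sigma\leq n-7$,
$\abs{\Sigma}:=\calH^n(\Sigma)<\infty$, and the associated varifold of
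multiplicity one is stationary. For $n\leq6$ this means that
$\sing\Sigma=\emptyset$.
\end{defn}

We do not require $\Sigma$ to be connected or two-sided. Integrals over $\Sigma$
are taken on $\reg\Sigma$ with respect to $\calH^n$. We write $A$ for the second
fundamental form, $\nu$ for a unit normal, and
\[
v=(1+\abs{A}^2)^{1/2}.
\]
By the monotonicity formula the ratios $r^{-n}\calH^n(\Sigma\cap B(x,r))$ are
bounded. Covering $\sing\Sigma$ by small balls therefore gives, for each
$1\leq p<7$, Lipschitz functions $0\leq\zeta_j\leq1$ that vanish near
$\sing\Sigma$ and satisfy
\begin{equation}\label{eq:zeta}
\zeta_j\to1\text{ on }\reg\Sigma,\qquad\int_\Sigma\abs{\nabla\zeta_j}^p\to0 .
\end{equation}

\subsection{Stability and index}
For $\phi\in C_c^1(\reg\Sigma)$ let
\[
B_\Sigma(\phi,\phi)=\int_\Sigma\abs{\nabla\phi}^2-\big(\abs{A}^2+\Ric(\nu,\nu)\big)\phi^2 .
\]
We call $\Sigma$ \emph{stable} in a ball of radius at most $r_0$ if
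$B_\Sigma(\phi,\phi)\geq0$ for all $\phi$ supported in that ball. Otherwise we
call the ball \emph{unstable}.

In such a ball $\reg\Sigma$ is two-sided. Indeed, otherwise some loop in the ball
would cross $\Sigma$ exactly once. It would bound a disc that misses
$\sing\Sigma$ and is transverse to $\reg\Sigma$, which is impossible by parity.
So in these balls $B_\Sigma$ is the second variation of area.

Let $I=\ind\Sigma$ be the Morse index of $\reg\Sigma$ with respect to compactly
supported normal variations. We may assume that it is finite. We only use the
following property.
\begin{enumerate}[label=(I)]
\item\label{hyp:I} \emph{There are at most $I$ functions with pairwise disjoint
supports, each supported in a ball of radius at most $r_0$, on which $B_\Sigma$ is
negative.}
\end{enumerate}
Our results therefore also hold when $I$ is the index of the scalar form
$B_\Sigma$, which is the quantity bounded in~\cite{Hie18}.

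\subsection{Statement of main results}
Recall the exponent $\gamma_n$ from \eqref{eq:gamma}.

\begin{thmA}
Let $\Sigma\subset M$ be a minimal hypersurface of index $I$, and let $\eps>0$.
Then
\begin{enumerate}[font=\upshape,label=(\roman*)]
\item $\int_\Sigma\abs{A}^2\leq C\big(\abs{\Sigma}+(1+I)^{3/(n+1)}\big)$,
\item $\int_\Sigma\Ric(\nu,\nu)\leq\eps\abs{\Sigma}+C(\eps)(1+I)^{\gamma_n}$.
\end{enumerate}
\end{thmA}

Set $q_n=n$ if $n\leq6$, and $q_n=4+\sqrt{8/n}$ if $n\geq7$.

\begin{thmB}
If $M$ has positive Ricci curvature, then every minimal hypersurface
$\Sigma\subset M$ of index $I$ satisfies
\begin{enumerate}[font=\upshape,label=(\roman*)]
\item $\abs{\Sigma}\leq C(1+I)^{\gamma_n}$,
\item $\int_\Sigma\abs{A}^q\leq C(1+I)^{(q+1)/(n+1)}$ for each $2\leq q<q_n$.
\end{enumerate}
\end{thmB}

Let $\Sigma_k$ be the support of a limit-interface obtained from the
$k$-parameter Allen--Cahn min-max construction of~\cite{GG18}. Then
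$\abs{\Sigma_k}\leq Ck^{1/(n+1)}$. By~\cite[Thm.~A]{Hie18} its singular set has
dimension at most $n-7$, and $B_{\Sigma_k}$ has index at most $k$. It is
stationary with multiplicity one, by \eqref{eq:zeta} with $p=1$. Our theorems
thus give the following.

\begin{corC}
For every metric on $M$ we have $\int_{\Sigma_k}\abs{A}^2\leq Ck^{3/(n+1)}$. If
the Ricci curvature is positive, then
$\int_{\Sigma_k}\abs{A}^q\leq Ck^{(q+1)/(n+1)}$ for each $2\leq q<q_n$.
\end{corC}

\begin{rem}\label{rem:sharp}
The exponent in Theorem~A(i) cannot be lowered. Let $S\subset T^3=\RR^3/\mathbb Z^3$
be Schwarz's primitive surface, and let $S_j\subset T^{n+1}$ be the preimage of
$S\times T^{n-2}$ under multiplication by $j$. Its area is a constant times $j$,
and $\int_{S_j}\abs{A}^2$ is a positive constant times $j^3$. Up to scaling,
$S_j$ is a cover of $S\times T^{n-2}$ of degree $j^{n+1}$. Neumann bracketing
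therefore gives $\ind S_j\leq Cj^{n+1}$.
\end{rem}

\section{Preliminary results}\label{sec:prelim}

Fix a minimal hypersurface $\Sigma$ of index $I<\infty$. We first locate the
balls in which it is stable, and then study its inscribed radius.

\subsection{The scale of stability and \texorpdfstring{$L^p$}{Lp}--bounds of curvature}

\begin{lem}\label{lem:sigma}
Every point of $M$ is the centre of a ball in which $\Sigma$ is stable. Moreover
there is a set $Z\subset M$ of at most $I$ points such that, with
\[
\sigma(x)=\min\{r_0,\dist(x,Z)\},
\]
$\Sigma$ is stable in $B(x,\sigma(x)/3)$ for all $x\notin Z$.
\end{lem}

\begin{proof}
Suppose that all small balls around $x$ are unstable. Points have zero capacity
in $\reg\Sigma$, so each of these balls supports a function that vanishes near
$x$ and on which $B_\Sigma$ is negative. This yields infinitely many such
functions with disjoint supports, contradicting \ref{hyp:I}. By compactness of
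$M$, the radii of the unstable balls have a positive lower bound.

Now choose unstable balls $B(z_i,r_i)$, $i\geq1$, successively. At each step
consider the unstable balls that are disjoint from those already chosen, and pick
one whose radius is at most twice the infimum of their radii. By \ref{hyp:I} this
stops after at most $I$ steps. Let $Z$ be the set of centres. Any unstable ball
$B(x,r)$ meets one of the chosen balls, and the first one that it meets has
$r_i\leq2r$. Hence $\sigma(x)<3r$.
\end{proof}

The function $\sigma$ is $1$-Lipschitz; if $Z$ is empty, then $\sigma\equiv r_0$.
We call an exponent $b\geq0$ \emph{admissible} if $b<2+\sqrt{8/n}$, or if $n=6$.
For such $b$ and for $t\in(0,r_0]$ put
\[
w(s)=\min\{1,(t/s)^b\},\qquad\calM=\int_Mw(\sigma)\,\sigma^{-3}.
\]
The weight $w$ is non-increasing, and
\begin{equation}\label{eq:w}
w(\theta s)\leq\theta^{-b}w(s)\quad\text{for }0<\theta\leq1 .
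\end{equation}
All constants below are independent of $t$.

\begin{lem}\label{lem:ambient}
\leavevmode
\begin{enumerate}[font=\upshape,label=(\alph*)]
\item If $0<\alpha<n+1$, then $\int_M\sigma^{-\alpha}\leq C(1+I)^{\alpha/(n+1)}$.
In particular $\calM<\infty$.
\item If $b>n-2$, then $\calM\leq C(1+I)t^{n-2}$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $\rho=r_0(1+I)^{-1/(n+1)}$. The integral over $\{\sigma\geq\rho\}$ is at
most $C\rho^{-\alpha}$. Using polar coordinates around the points of $Z$, the
integral over $\{\sigma<\rho\}$ is at most
$CI\rho^{n+1-\alpha}\leq C\rho^{-\alpha}$.

(b) In the same way,
$\calM\leq Ct^b+CI\int_0^{r_0}w(r)r^{n-3}\,dr\leq C(1+I)t^{n-2}$.
\end{proof}

The points where the curvature is much larger than $1/\sigma$ carry only a small
part of the weighted curvature integral.

\begin{lem}\label{lem:high}
We have $v\in L^2(\Sigma)$. For each admissible $b$ there are numbers $e(L)$,
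depending only on $M$, $b$ and $L$, with $e(L)\to0$ as $L\to\infty$ and
\[
\int_{\Sigma\cap\{\sigma v\geq L\}}w(\sigma)(\sigma v)^b\big(v^2+\abs{\nabla\log v}^2\big)
\leq e(L)\int_\Sigma w(\sigma)v^2
\]
for all sufficiently large $L$.
\end{lem}

\begin{proof}
The first claim follows from Lemmas~\ref{lem:sigma} and~\ref{lem:ssy}.

Suppose that $b<2+\sqrt{8/n}$, and choose $p\in[4,4+\sqrt{8/n})$ with $p>b+2$.
Take a maximal disjoint family of balls $B(x_j,\sigma(x_j)/100)$ with
$x_j\notin Z$. As $\sigma$ is $1$-Lipschitz, the balls $B(x_j,\sigma(x_j)/20)$
cover $M\setminus Z$, and the balls $B(x_j,\sigma(x_j)/5)$ have bounded overlap.
On each of the latter $\Sigma$ is stable, and $\sigma$ and $w(\sigma)$ vary by
bounded factors. Summing the estimate of Lemma~\ref{lem:ssy} over these balls
gives
\[
\int_\Sigma w(\sigma)(\sigma v)^{p-2}\big(v^2+\abs{\nabla\log v}^2\big)
\leq C\int_\Sigma w(\sigma)v^2 .
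\]
So we may take $e(L)=CL^{b+2-p}$.

If $n=6$, we use that every smooth, connected, complete, two-sided stable minimal
immersion of a $6$-manifold into $\RR^7$ is a hyperplane
\cite[Thm.~1.1]{HLW26}. By the usual point-picking and blow-up argument, stability
in $B(x,\sigma(x)/3)$ then implies $\sigma(x)v(x)\leq C$. The domain of
integration is thus empty for large $L$.
\end{proof}

\subsection{The inscribed radius}
Let $\hS$ be the unit normal bundle of $\reg\Sigma$. It is a double cover of
$\reg\Sigma$, and we lift the metric and the functions $v$ and $\sigma$ to it. For
$\xi=(x,\nu)\in\hS$ let $c_\xi(s)=\exp_x(s\nu)$.

\begin{defn}
The \emph{inscribed radius} at $\xi\in\hS$ is
\[
\delta(\xi)=\sup\{s\in(0,r_0]\mid\dist(c_\xi(s),\Sigma)=s\}.
\]
\end{defn}

The function $\delta$ is positive, and continuous by Lemma~\ref{lem:cut}. As usual
for a cut distance, the map $(\xi,s)\mapsto c_\xi(s)$ is a diffeomorphism from
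$\{0<s<\delta(\xi)\}$ onto its image. We denote its Jacobian by $J(\xi,s)$.

\begin{lem}\label{lem:volume}
For $0<\theta\leq1$ and $0<t\leq r_0$,
\[
\calH^n\{\delta\geq t\}\leq\frac Ct,\qquad
\int_{\{\delta\geq\theta\sigma\}}w(\sigma)\sigma^{-2}\leq\frac C\theta\,\calM .
\]
\end{lem}

\begin{proof}
Fix $\xi$, and let $o=c_\xi(\delta)$ and $d=\dist(\cdot,\Sigma)$. We have
$d+\dist(o,\cdot)\geq\delta$, with equality along $c_\xi([0,\delta])$. Hence
$\partial_s\log J=\Delta d\geq-2n/(\delta-s)$, and $J\geq4^{-n}$ for
$s\leq\delta/2$. It follows that
\[
\int_{\hS}\int_0^{\delta(\xi)/2}f(c_\xi(s))\,ds\,d\calH^n(\xi)\leq4^n\int_Mf
\]
for all measurable $f\geq0$. The choice $f=1$ gives the first inequality. For the
second take $f=w(\sigma)\sigma^{-3}$, and keep only the range
$s\leq\theta\sigma(x)/2$. There $f(c_\xi(s))$ is comparable to $f(x)$.
\end{proof}

\begin{lem}\label{lem:touch}
If $y\in\Sigma$ lies on the boundary of an open ball of radius at most $r_0$ that
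is disjoint from $\Sigma$, then $y\in\reg\Sigma$.
\end{lem}

\begin{proof}
A tangent cone at $y$ is stationary and lies in a half-space. It is therefore a
multiple of a hyperplane \cite[\S36, \S41]{Sim83}. Near $y$ the hypersurface is
stable and two-sided, and $\calH^{n-2}(\sing\Sigma)=0$. By the sheeting theorem of
Schoen and Simon \cite[Thm.~1]{SS81}, near $y$ it is a finite union of ordered
minimal graphs. Those through $y$ coincide by the strong maximum principle.
\end{proof}

\subsection{A differential inequality for the inscribed radius}\label{sec:diffineq}
Let $S_s$ be the second fundamental form of the parallel hypersurface
$\xi\mapsto c_\xi(s)$. Its sign is chosen so that the induced metric $g_s$
satisfies $\partial_sg_s=2S_s$. In a parallel frame along $c_\xi$ we have the
Riccati equation $S'=-S^2-R$, where $\abs{R}\leq C\leq Cv^2$. Also
$\abs{S_0}=\abs{A}$ and $\operatorname{tr}S_0=0$.

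Hence there is $\eta_0=\eta_0(M)\in(0,r_0)$ with the following property. If
$\eta\leq\eta_0$ and $0\leq sv(\xi)\leq\eta$, then $c_\xi(s)$ is not a focal
point, $\abs{S_s-S_0}\leq Csv^2$, and
\begin{equation}\label{eq:riccati}
\begin{gathered}
g_s=(1+O(\eta))g_0,\qquad J=1+O(\eta),\\
\operatorname{tr}S_s=-s\big(\abs{A}^2+\Ric(\nu,\nu)+O(\eta v^2)\big).
\end{gathered}
\end{equation}
Here and below the implied constants depend only on $M$. For such $s$ define the
positive definite tensor
\[
P(\xi,s)=J(\xi,s)\,g_s^{-1}.
\]
It satisfies $\divg(P(\cdot,s)\,df)=J\Delta_{g_s}f$, where the divergence is that
of $(\hS,g_0)$. Let
\[
\Omega=\{\xi\in\hS\mid\delta(\xi)v(\xi)<\eta\}.
\]
This is an open set, on which $\delta$ is locally semiconcave by
Lemma~\ref{lem:cut}. On $\Omega$ we abbreviate $P=P(\xi,\delta(\xi))$.

\begin{prop}\label{prop:diffineq}
There is $C_0=C_0(M)$ such that for all sufficiently small $\eta$, depending only
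on $M$,
\[
\divg(P\,d\log\delta)\leq-\tfrac12\abs{\nabla\log\delta}^2-F,\qquad
F:=\tfrac12\abs{A}^2+\Ric(\nu,\nu)-C_0\eta v^2,
\]
in the sense of distributions on $\Omega$.
\end{prop}

\begin{proof}
A semiconcave function is locally Lipschitz and twice differentiable almost
everywhere, and the singular part of its distributional Hessian is non-positive
\cite[Ch.~6]{EG15}. As $P$ is locally Lipschitz and positive definite, it suffices
to prove the inequality at a point $\xi=(x,\nu)\in\Omega$ where $\delta$ is twice
differentiable. Write $s=\delta(\xi)$ and $o=c_\xi(s)$. Since $o$ is not a focal
point, the normal coordinate along the geodesics $c_{\xi'}$, for $\xi'$ near
$\xi$, defines a smooth function $d_1$ near $o$. It satisfies
$\abs{\nabla d_1}=1$ and $\Delta d_1(o)=\operatorname{tr}S_s$.

\emph{Step 1: an upper barrier.} By Lemma~\ref{lem:cut} there is a second point
$y\in\Sigma\setminus\{x\}$ at distance $s$ from $o$. It is regular by
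Lemma~\ref{lem:touch}. Let $\bar c$ be the unit speed geodesic from $y$ to $o$.
For small $\tau>0$, bend $\Sigma$ near $y$ away from $o$, by taking the normal
graph of $-\frac\tau2\dist_\Sigma(y,\cdot)^2$.

The index form of $\bar c$ relative to $\Sigma$ is non-negative. The bending adds
$\tau\abs{X(0)}^2$ to its value on a vector field $X$. This makes it positive
definite, because $s<\inj M$. So $o$ is not a focal point of the bent
hypersurface, whose normal coordinate defines a smooth function $d_2$ near $o$.
It satisfies $\abs{\nabla d_2}=1$, $d_2(o)=s$ and
$\nabla d_2(o)=\bar c'(s)\neq\nabla d_1(o)$. The normal geodesics of the bent
hypersurface cross $\Sigma$, so $\dist(\cdot,\Sigma)\leq d_2$ near $o$. The traced
Riccati equation gives
\begin{equation}\label{eq:d2}
\Delta d_2(o)\leq n\tau-\int_0^s\Ric(\bar c',\bar c').
\end{equation}

Since $\langle\nabla d_2-\nabla d_1,\nabla d_1\rangle<0$ at $o$, the hypersurface
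$\Gamma=\{d_1=d_2\}$ is near $o$ a graph $\xi'\mapsto c_{\xi'}(h(\xi'))$, with $h$
smooth and $h(\xi)=s$. Just beyond $\Gamma$ we have
$\dist(\cdot,\Sigma)\leq d_2<d_1$. Hence $\delta\leq h$ near $\xi$, and so
$dh=d\delta$ and $\Hess\delta\leq\Hess h$ at $\xi$.

\emph{Step 2: an identity for the barrier.} Let $Q=\abs{dh}^2_{g_s}$ at $\xi$. We
claim that at $\xi$
\begin{equation}\label{eq:identity}
\divg\big(P(\cdot,h)\,dh\big)=J\,\frac{1+Q}2\,(\Delta d_1+\Delta d_2)(o).
\end{equation}

Extend $h$ near $o$ to be constant along the geodesics $c_{\xi'}$. In this step
gradients and Hessians are those of $M$ at $o$. Both $d_2-d_1$ and $d_1-h$ vanish
on $\Gamma$. Hence there is $\lambda\neq0$ such that
\begin{equation}\label{eq:lambda}
\begin{aligned}
\nabla(d_2-d_1)&=-\lambda\nabla(d_1-h),\\
\Hess(d_2-d_1)&=-\lambda\Hess(d_1-h)\quad\text{on }T_o\Gamma .
\end{aligned}
\end{equation}
The first equation reads $\nabla d_2=(1-\lambda)\nabla d_1+\lambda\nabla h$.
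Taking norms gives $\lambda=2/(1+Q)$, and therefore
\begin{equation}\label{eq:angle}
\abs{\nabla d_1+\nabla d_2}^2=\frac{4Q}{1+Q}.
\end{equation}

Let $e_1,\dots,e_n$ be an orthonormal basis of $(\nabla d_1)^\perp$, and put
$X_i=e_i+h_i\nabla d_1\in T_o\Gamma$ with $h_i=e_i(h)$. Then
$\langle X_i,X_j\rangle=\delta_{ij}+h_ih_j$, and
$\langle X_i,\nabla d_1\rangle=\langle X_i,\nabla d_2\rangle=h_i$. So for $l=1,2$
the projections of the $X_i$ onto $(\nabla d_l)^\perp$ are orthonormal. As
$\Hess d_l(\nabla d_l,\cdot)=0$, it follows that
\[
\sum_i\Hess d_l(X_i,X_i)=\Delta d_l\qquad(l=1,2).
\]
Next, $\langle\nabla h,\nabla d_1\rangle\equiv0$. This gives
$\sum_i\Hess h(e_i,e_i)=\Delta_{g_s}h$, as well as
$\Hess h(e_i,\nabla d_1)=-S_s(e_i,\nabla h)$ and
$\Hess h(\nabla d_1,\nabla d_1)=0$. Hence
\[
\sum_i\Hess h(X_i,X_i)=\Delta_{g_s}h-2S_s(\nabla h,\nabla h).
\]
Evaluating the second equation of \eqref{eq:lambda} on the $X_i$ and summing, we
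obtain
\[
\Delta_{g_s}h-2S_s(\nabla h,\nabla h)=\Delta d_1+\frac{1+Q}2(\Delta d_2-\Delta d_1).
\]
Finally, $\partial_sJ=J\Delta d_1$ and $\partial_sg_s=2S_s$, so that
\begin{align*}
\divg\big(P(\cdot,h)\,dh\big)&=J\Delta_{g_s}h+(\partial_sP)(dh,dh)\\
&=J\big(\Delta_{g_s}h+Q\Delta d_1-2S_s(\nabla h,\nabla h)\big).
\end{align*}
The last two displays prove \eqref{eq:identity}.

\emph{Step 3: conclusion.} By Step~1, $\divg(P\,d\delta)$ at $\xi$ is at most the
left-hand side of \eqref{eq:identity}, and $Q=\abs{d\delta}^2_{g_s}$ does not
depend on $\tau$. By \eqref{eq:angle} and $s\leq\eta$,
\[
\Ric(\bar c',\bar c')=\Ric(\nu,\nu)+O\big(\eta+\min\{1,\sqrt Q\}\big).
\]
We insert this, \eqref{eq:riccati} and \eqref{eq:d2} into \eqref{eq:identity}, and
let $\tau\to0$. This gives $s^{-1}\divg(P\,d\delta)\leq J(1+Q)T$, where
\[
T=-\tfrac12\abs{A}^2-\Ric(\nu,\nu)+C\eta v^2+C\min\{1,\sqrt Q\}.
\]
For small $\eta$ we have $T\leq C$, so $(1+Q)T\leq T+CQ$. Using $s\leq\eta$ once
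more,
\[
\sqrt Q+Q\leq\eta+2Q/\eta\leq\eta+2\eta Q/s^2 .
\]
As $J=1+O(\eta)$, it follows that
\[
s^{-1}\divg(P\,d\delta)\leq-\tfrac12\abs{A}^2-\Ric(\nu,\nu)+C_0\eta v^2+C\eta Q/s^2 .
\]
Now $\divg(P\,d\log\delta)=s^{-1}\divg(P\,d\delta)-JQ/s^2$, and
$Q/s^2=(1+O(\eta))\abs{\nabla\log\delta}^2$. This proves the proposition for small
$\eta$.
\end{proof}

\section{Proof of the main results (Theorems A and B)}\label{sec:proof}

\subsection{The weighted estimate}
Both theorems follow from the next proposition. Its first inequality bounds an
integral over all the sheets of $\Sigma$ by an integral over $M$ that depends only
on $Z$ and the weight.

\begin{prop}\label{prop:main}
Let $b$ be admissible and $\eps>0$. Then for all $t\in(0,r_0]$,
\begin{gather}
\int_{\hS}w(\delta)\Big(\tfrac14\abs{A}^2+\Ric(\nu,\nu)-\eps\Big)\leq C(\eps)\calM,
\label{eq:main1}\\
\int_{\hS}w(\sigma)v^2\leq2\int_{\hS}w(\delta)v^2+C(\eps)\calM .\label{eq:main2}
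\end{gather}
\end{prop}

\begin{proof}
We will choose first $\eta$ small and then $L\geq1$ large. Set
\[
m=\max\{v,L/\sigma\},\qquad G=\{\xi\in\hS\mid\delta m\leq\eta/4\},
\]
and write $G^c=\hS\setminus G$. The set $G$ is the part of $\hS$ on which we use
Proposition~\ref{prop:diffineq} without loss. The errors are measured by
\[
\calE=\int_{G^c}\big(w(\delta)+w(\sigma)\big)\big(v^2+\abs{\nabla\log m}^2\big).
\]
We also put $X=\int_Gw(\delta)v^2$, which is finite by Lemma~\ref{lem:high}. On
$G$ we have $\delta\leq\sigma$, and therefore
\begin{equation}\label{eq:split}
\int_{\hS}w(\sigma)v^2\leq X+\calE .
\end{equation}

\emph{Step 1: for each $\eta$ there is $L=L(\eta)$ such that}
\begin{equation}\label{eq:error}
\calE\leq\eta X+C(\eta)\calM .
\end{equation}

On $G^c\cap\{\sigma v\geq L\}$ we have $m=v$ and $\delta>\eta/(4v)$. By
\eqref{eq:w}, both $w(\delta)$ and $w(\sigma)$ are at most
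$(4\sigma v/\eta)^bw(\sigma)$ there. By Lemma~\ref{lem:high}, this set contributes
at most $2(4/\eta)^be(L)\int_{\hS}w(\sigma)v^2$ to $\calE$.

On $G^c\cap\{\sigma v<L\}$ we have $m=L/\sigma$ and $\delta>\theta\sigma$, where
$\theta=\eta/(4L)$. Here $v\leq L/\sigma$ and $\abs{\nabla\log m}\leq1/\sigma$. The
integrand is thus at most $C(\eta,L)w(\sigma)\sigma^{-2}$. By
Lemma~\ref{lem:volume}, this set contributes at most $C(\eta,L)\calM$.

In particular $\calE<\infty$. Choose $L$ with $2(4/\eta)^be(L)\leq\eta/2$. Then
\eqref{eq:split} gives $\calE\leq\frac\eta2(X+\calE)+C(\eta)\calM$, which implies
\eqref{eq:error}.

\emph{Step 2: there is $C_1$, independent of $\eta$ and $L$, such that}
\begin{equation}\label{eq:tested}
\int_{\hS}w(\delta)F\leq C_1\calE .
\end{equation}

Fix a smooth non-increasing function $\chi_0$ that equals $1$ on $[0,1/4]$ and $0$
on $[1/2,\infty)$. Let $\chi=\chi_0(\delta m/\eta)$. With $\zeta_j$ as in
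\eqref{eq:zeta} for $p=2$, put
\[
\psi=w(\delta)\chi^2\zeta_j^2 .
\]
As $\delta$ is positive and continuous, $\chi$ vanishes near the points of $\hS$
that lie over $Z$. So $\psi$ is Lipschitz, with compact support in $\Omega$.
Proposition~\ref{prop:diffineq} gives
\[
\int_{\hS}\psi\Big(F+\tfrac12\abs{\nabla\log\delta}^2\Big)\leq\int_{\hS}P(d\log\delta,d\psi).
\]
For fixed $m$ and $\zeta_j$, the function $\psi$ is non-increasing in $\delta$.
The terms of $d\psi$ in which $\delta$ is differentiated therefore contribute a
non-positive amount to the right-hand side. The term in which $m$ is
differentiated vanishes almost everywhere on $G$. Since $P\leq2g_0^{-1}$, the
right-hand side is at most
\begin{multline*}
C\int_{\hS}w(\delta)\chi\zeta_j\abs{\nabla\log\delta}
\big(\mathbf 1_{G^c}\abs{\nabla\log m}+\abs{\nabla\zeta_j}\big)\\
\leq\frac12\int_{\hS}\psi\abs{\nabla\log\delta}^2+C\calE+C\int_{\hS}\abs{\nabla\zeta_j}^2 .
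\end{multline*}
We cancel the gradient terms and let $j\to\infty$. As $\abs{F}\leq Cv^2$ is
integrable, we get $\int_{\hS}w(\delta)\chi^2F\leq C\calE$. Since $\chi=1$ on $G$,
we also have $\int_{\hS}w(\delta)(1-\chi^2)\abs{F}\leq C\calE$. This proves
\eqref{eq:tested}.

\emph{Step 3: conclusion.} By \eqref{eq:error}, \eqref{eq:tested} and the
definition of $F$,
\[
\int_{\hS}w(\delta)\Big(\tfrac12\abs{A}^2+\Ric(\nu,\nu)\Big)
\leq(C_0+C_1)\eta\int_{\hS}w(\delta)\big(1+\abs{A}^2\big)+C(\eta)\calM .
\]
Choosing $\eta$ with $(C_0+C_1)\eta\leq\min\{\eps,1/4\}$ gives \eqref{eq:main1}.
The inequality \eqref{eq:main2} follows from \eqref{eq:split} and
\eqref{eq:error}.
\end{proof}

\subsection{Arbitrary metrics: proof of Theorem A}
For (i), take $b=0$ and $\eps=1$ in \eqref{eq:main1}. Then $w\equiv1$, and
\[
\int_\Sigma\abs{A}^2\leq C\abs{\Sigma}+C\int_M\sigma^{-3}.
\]
As $3<n+1$, Lemma~\ref{lem:ambient}(a) bounds the last integral by
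$C(1+I)^{3/(n+1)}$.

For (ii), note that $0\leq w\leq1$, and that $w(\delta)=1$ where $\delta\leq t$.
By \eqref{eq:main1} and Lemma~\ref{lem:volume},
\begin{equation}\label{eq:ric}
\begin{aligned}
2\int_\Sigma\Ric(\nu,\nu)&\leq\int_{\hS}w(\delta)\Ric(\nu,\nu)+C\calH^n\{\delta\geq t\}\\
&\leq2\eps\abs{\Sigma}+C(\eps)\big(\calM+t^{-1}\big).
\end{aligned}
\end{equation}
We take $t=r_0(1+I)^{-\gamma_n}$, so that $t^{-1}=C(1+I)^{\gamma_n}$. It remains
to choose $b$.

If $n\leq6$, there is an admissible $b>n-2$; for $n\leq5$ this is because
$n-2<2+\sqrt{8/n}$. By Lemma~\ref{lem:ambient}(b),
\[
\calM\leq C(1+I)t^{n-2}\leq C(1+I)^{1/(n-1)}.
\]
If $n\geq7$, we take $b=2$. By Lemma~\ref{lem:ambient}(a),
\[
\calM\leq t^2\int_M\sigma^{-5}\leq Ct^2(1+I)^{5/(n+1)}\leq C(1+I)^{5/(3(n+1))}.
\]
In both cases \eqref{eq:ric} gives (ii). The second choice is also available for
$n=6$, where it yields the exponent $5/21$ without using~\cite{HLW26}.\qed

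\subsection{Positive Ricci curvature: proof of Theorem B}
Let $\Ric\geq\kappa>0$. Part (i) is Theorem~A(ii) with $\eps=\kappa/2$.

For (ii), let $2\leq q<q_n$ and $b=q-2$. This exponent is admissible, and
$q+1<n+1$. With $\eps=\kappa/2$, the inequality \eqref{eq:main1} gives
$\int_{\hS}w(\delta)v^2\leq C\calM$. By \eqref{eq:main2}, also
$\int_\Sigma w(\sigma)v^2\leq C\calM$. Applying Lemma~\ref{lem:high} with one
fixed large $L$, we obtain
\[
\int_\Sigma w(\sigma)(\sigma v)^bv^2\leq\big(L^b+e(L)\big)\int_\Sigma w(\sigma)v^2
\leq C\calM\leq Ct^b\int_M\sigma^{-3-b}.
\]
As $t\downarrow0$, the function $t^{-b}w(\sigma)$ increases to $\sigma^{-b}$.
Dividing by $t^b$ and using monotone convergence and
Lemma~\ref{lem:ambient}(a), we conclude that
\[
\int_\Sigma v^q\leq C\int_M\sigma^{-(q+1)}\leq C(1+I)^{(q+1)/(n+1)}.
\]
This completes the proof.\qed

\appendix

\section{The Schoen--Simon--Yau estimate}\label{app:ssy}

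The following estimate is obtained by the argument of~\cite{SSY75}. We include
the derivation because we need a right-hand side that involves $\int v^2$, with a
constant that is independent of the area.

\begin{lem}\label{lem:ssy}
Let $4\leq p<4+\sqrt{8/n}$ and $4r\leq r_0$. If $\Sigma$ is stable in $B(x,4r)$,
then $v\in L^p(\Sigma\cap B(x,r))$ and
\[
\int_{\Sigma\cap B(x,r)}(rv)^{p-2}\big(v^2+\abs{\nabla\log v}^2\big)
\leq C\int_{\Sigma\cap B(x,4r)}v^2 .
\]
\end{lem}

\begin{proof}
Simons' inequality in the form \cite[(1.34)]{SSY75} states that for every
$0<\beta<2/n$,
\[
\abs{A}\Delta\abs{A}+\abs{A}^4\geq\beta\abs{\nabla\abs{A}}^2-C(\beta)\big(1+\abs{A}^2\big)
\]
where $A\neq0$. Since $\abs{\nabla v}\leq\abs{\nabla\abs{A}}$, it implies
\[
v\Delta v\geq\beta\abs{\nabla v}^2-(\abs{A}^2+C)v^2\quad\text{on }\reg\Sigma .
\]
Let $a=(p-2)/2$. Then $(a-1)^2<2/n$, so we can fix $\beta$ with
$a^2<2a-1+\beta$.

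Let $\phi\geq0$ be Lipschitz, with compact support in $\reg\Sigma\cap B(x,4r)$.
Multiplying the last inequality by $v^{2a-2}\phi^2$ and integrating gives
\[
(2a-1+\beta)\int v^{2a-2}\abs{\nabla v}^2\phi^2
\leq\int(\abs{A}^2+C)v^{2a}\phi^2-2\int v^{2a-1}\phi\langle\nabla v,\nabla\phi\rangle .
\]
Stability, applied to $v^a\phi$, gives
\begin{multline*}
\int\abs{A}^2v^{2a}\phi^2\leq a^2\int v^{2a-2}\abs{\nabla v}^2\phi^2
+2a\int v^{2a-1}\phi\langle\nabla v,\nabla\phi\rangle\\
+\int v^{2a}\big(\abs{\nabla\phi}^2+C\phi^2\big).
\end{multline*}
Combining these and using Young's inequality, we get
\begin{equation}\label{eq:ssy}
\int\big(v^p+v^{p-4}\abs{\nabla v}^2\big)\phi^2\leq C\int v^{p-2}\big(\phi^2+\abs{\nabla\phi}^2\big).
\end{equation}

Replacing $\phi$ by $\phi^{p/2}$ and using H\"older's inequality yields
$\int v^p\phi^p\leq C\int(\phi^p+\abs{\nabla\phi}^p)$. As $p<7$, the cut-off
functions \eqref{eq:zeta} show that $v^p$ is integrable on $\Sigma\cap K$ for
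every compact $K\subset B(x,4r)$. By H\"older's inequality again,
$\int_{\Sigma\cap K}v^{p-2}\abs{\nabla\zeta_j}^2\to0$. Hence \eqref{eq:ssy} holds
for all Lipschitz $\phi$ with compact support in $B(x,4r)$.

With a standard cut-off function, \eqref{eq:ssy} bounds the left-hand side of the
lemma by
\[
C\int_{\Sigma\cap B(x,2r)}(rv)^{p-4}v^2\leq C\int_{\Sigma\cap B(x,2r)}\big(v^2+r^2v^4\big),
\]
where we used $0\leq p-4\leq2$. The case $p=4$ of \eqref{eq:ssy} bounds the last
integral by $C\int_{\Sigma\cap B(x,4r)}v^2$.
\end{proof}

\section{Regularity of the inscribed radius}\label{app:cut}

These facts are standard for the cut locus of a smooth closed submanifold. We
check that singular points of $\Sigma$ cause no difficulty. The set $\Omega$ is
the one defined in Section~\ref{sec:diffineq}.

\begin{lem}\label{lem:cut}
The function $\delta$ is continuous on $\hS$ and locally semiconcave on $\Omega$.
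For each $\xi=(x,\nu)\in\Omega$ there is $y\in\Sigma\setminus\{x\}$ with
$\dist(c_\xi(\delta(\xi)),y)=\delta(\xi)$.
\end{lem}

\begin{proof}
Limits of minimising segments are minimising, so $\delta$ is upper
semicontinuous. We use the following observation repeatedly. If $c_\xi(s)$ is not
a focal point, then the normal exponential map of $\reg\Sigma$ is injective near
$s\nu$. Consequently, let $\xi_j=(x_j,\nu_j)\to\xi$ and $s_j\to s\leq\delta(\xi)$.
If $y_j\in\Sigma$ is a nearest point to $c_{\xi_j}(s_j)$, and $y_j\to x$, then
$y_j=x_j$ for large $j$.

Suppose that $\xi_j\to\xi$ and $\delta(\xi_j)\to s<\delta(\xi)$. Choose
$s_j>\delta(\xi_j)$ with $s_j\to s$. The nearest points $y_j$ to
$c_{\xi_j}(s_j)$ differ from $x_j$. But $c_\xi(s)$ is not focal, and $x$ is its
only nearest point, so $y_j\to x$. This contradicts the observation. Hence
$\delta$ is continuous.

Now let $\xi\in\Omega$. Then $\delta(\xi)<r_0$, and $c_\xi(\delta(\xi))$ is not
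focal. Take $\xi_j=\xi$ and $s_j\downarrow\delta(\xi)$. By the observation, a
subsequence of the nearest points $y_j$ converges to a point $y\neq x$. This is
the required second nearest point.

The observation also gives $\rho>0$ such that, for all $\xi'=(x',\nu')$ near
$\xi$, every second nearest point $y'$ to $c_{\xi'}(\delta(\xi'))$ satisfies
$\dist(x',y')\geq\rho$. For such $\xi'$ and $y'$, consider the smooth function
\[
(\xi'',s)\mapsto\dist(c_{\xi''}(s),y')-s
\]
near $(\xi',\delta(\xi'))$. It vanishes at that point. Its $s$-derivative there is
negative and bounded away from zero, uniformly in $\xi'$, because
$\dist(x',y')\geq\rho$. By the implicit function theorem, its zero set is the
graph of a function $h$, defined on a neighbourhood of $\xi'$ of uniform size and
with uniform $C^2$ bounds. We have $\delta\leq h$, with equality at $\xi'$. Thus
$\delta$ is semiconcave near $\xi$.
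\end{proof}

\end{document}
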